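\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Pic}{\operatorname{Pic}}

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
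\newtheorem{Defn}{Definition}
\newtheorem{Ex}{Examples}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Fibre powers of the universal elliptic curve]{Rational equivalence, numerical equivalence and fibre powers of the universal elliptic curve over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kahn proved that rational and numerical equivalence coincide on those varieties of abelian type over a finite field which satisfy the Tate conjecture. The second hypothesis has recently become superfluous. We weaken the first, and reach motives which are not known to be of abelian type, or even finite-dimensional. In particular the conjectures of Tate, Beilinson and Parshin hold, over every finite field and for every $n$, for the moduli space $\Mb_{1,n}$ of stable pointed curves of genus one, and its rational Chow ring is tautological. Rational and numerical equivalence also coincide on all powers of the generic elliptic curve in characteristic $p$. The main step is a Cayley--Hamilton theorem for Frobenius on Scholl's Chow motives of level $3$ and $4$.
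\end{abstract}
\maketitle

\section*{Introduction}

Let $k$ be a field with $q$ elements, of characteristic $p$, and let $l\ne p$ be a prime. Chow groups and motives have rational coefficients throughout. For a smooth projective $k$-variety $X$, one expects the following for every $n$.
\begin{itemize}
\item[(T)] The cycle map $CH^n(X)\otimes\Q_l\to H^{2n}(X_{\bar k},\Q_l(n))^{\mathrm{Gal}(\bar k/k)}$ is onto (Tate).
\item[(B)] Every numerically trivial element of $CH^n(X)$ is zero (Beilinson).
\item[(P)] The motivic cohomology $H^i(X,\Q(n))$ vanishes for $i\ne 2n$ (Parshin).
\end{itemize}

Soul\'e \cite{soule} obtained the first cases by studying the action of Frobenius on Chow motives. Let $B(k)$ be the class of varieties \emph{of abelian type}: their motives lie in the thick rigid category generated by Artin motives and abelian varieties. Kahn \cite[Th.~1 and Cor.~2.2]{kahn} showed that (T) implies (B) and (P) for $X\in B(k)$. This covered products of elliptic curves. Conjecture (T) was later proved for abelian fourfolds \cite{broe} and fivefolds \cite{li}. It now holds for all abelian varieties over $k$, by the preprint \cite{oai} combined with Milne's theorem \cite{milne}; see \cite[Th.~3.1]{milne2}. Thus (T), (B) and (P) hold on all of $B(k)$, and the one remaining restriction in Kahn's theorem is that $X$ be of abelian type.

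We go beyond it by letting the elliptic curve move. For $N\ge3$ prime to $p$ and $m\ge 1$, let $\sW_m(N)$ be Scholl's Chow motive \cite{scholl} attached to the cusp forms of weight $m+2$ for $\Gamma(N)$. It is a summand of the motive of the Kuga--Sato variety $\Wb_m(N)$, which compactifies the $m$-th fibre power of the universal elliptic curve. Its cohomology is pure of weight $m+1$.

\begin{Defn}
a) A \emph{modular motive} over $k$ is a tensor product
\[A\otimes\sW_{m_1}(N_1)\otimes\dots\otimes\sW_{m_s}(N_s),\qquad s\ge1,\]
with $A$ of abelian type and each $N_i\in\{3,4\}$ prime to $p$. It is \emph{non-resonant} if no eigenvalue of Frobenius on its cohomology has the form $\zeta q^n$, with $\zeta$ a root of unity and $n\in\Z$.

b) $B^+(k)$ is the class of smooth projective varieties, or smooth proper Deligne--Mumford stacks, whose motive becomes, over some finite extension of $k$, a direct summand of $A\oplus M$, where $A$ is of abelian type and $M$ is a finite sum of non-resonant modular motives.
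\end{Defn}

A modular motive whose weights are all odd is non-resonant, by the Riemann hypothesis \cite{weil1}.

\begin{Ex}[see Prop.~\ref{examples}]
The class $B^+(k)$ contains $B(k)$, and also:

a) the moduli space $\Mb_{1,n}$, for every $n\ge1$ and every $p$;

b) for $p$ odd and every $n\ge1$, the smooth projective variety $K_n$ of dimension $n+1$ obtained by blowing up the fixed locus of the fibrewise involution $-1$ of $\Wb_n(4)$ and dividing by this involution;

c) the product of one of these with any member of $B(k)$ which has no odd cohomology;

d) the Kuga--Sato variety $\Wb_n(N)$, $N\in\{3,4\}$, provided that $\sW_m(N)$ is non-resonant for all odd $m\le n$.
\end{Ex}

\begin{Thm}[Th.~\ref{main}]\label{T1}
Rational and numerical equivalence coincide on every $X\in B^+(k)$. Moreover $X$ satisfies \textup{(T)} and \textup{(P)}.
\end{Thm}

\begin{Cor}[Cor.~\ref{m1n}]\label{C1}
For every finite field $k$ and every $n\ge1$, the Chow ring of $\Mb_{1,n}$ over $k$ is spanned by the closures of the strata of fixed dual graph. After tensoring with $\Q_l$, it maps isomorphically onto the even cohomology.
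\end{Cor}

The Chow ring of $\Mb_{1,n}$ was understood for $n\le10$ \cite{bel,cl}. From $n=11$ on, cusp forms occur in the cohomology \cite{cf}, and the analogue of Corollary~\ref{C1} over $\C$ is false. The predictions of Beilinson's conjectures for these Chow groups are discussed in \cite[\S6.2]{ckppps}.

The next statement carries Kahn's theorem on powers of an elliptic curve over to a non-constant curve.

\begin{Cor}[Cor.~\ref{generic}]\label{C2}
Let $E$ be the generic Weierstrass curve, over the field $k(a_1,a_2,a_3,a_4,a_6)$. Rational and numerical equivalence coincide on $E^n$ for every $n$.
\end{Cor}

The preprint \cite{oai} is used only for the summand $A$ in Definition 1 b). Examples a), b), d) and both corollaries are independent of it.

In Kahn's proof, finite-dimensionality in the sense of Kimura \cite{kimura} supplies a polynomial equation for Frobenius in the Chow ring of correspondences. Finite-dimensionality is not known for $\sW_m(N)$ in general, and we obtain the equation in another way.

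\begin{Thm}[Th.~\ref{frob}]\label{T2}
Let $N\in\{3,4\}$, $q\equiv1\pmod N$ and $m\ge1$. The Frobenius endomorphism of the Chow motive $\sW_m(N)$ over $k$ is killed by a nonzero rational polynomial whose roots are all eigenvalues of Frobenius on its cohomology.
\end{Thm}

The proof has three ingredients. The first is a rational equivalence between Hecke correspondences, which comes from an Euler class on a projective space of maps from one elliptic curve to the ambient space of another. Such linear compactifications and their Euler classes are borrowed from Gromov--Witten theory \cite{givental,cfk}. In weight $2$, relations between Hecke correspondences are given by Borcherds products \cite{borcherds}. The second ingredient is the nilpotence theorem of Kimura and Andr\'e--Kahn \cite{kimura,ak}, which we apply only to the fibres. The third is the congruence relation of Eichler and Shimura. The passage from Theorem~\ref{T2} to Theorem~\ref{T1} is Soul\'e's argument; see also \cite{geisser}.

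In \S\ref{s1} we establish two properties of Scholl's projector. The rational equivalence is constructed in \S\ref{s2}. Theorems~\ref{T2} and~\ref{T1} are proved in \S\ref{s3}, and the examples and corollaries in \S\ref{s4}. In \S\ref{s5} we say what is left open.

\section{Scholl's motives}\label{s1}

Motives are covariant, as in \cite{kahn}, and $L$ is the Lefschetz motive. Fix $N\in\{3,4\}$ and put
\[r=N-2,\qquad G=\Z/N\times\mu_N .\]
Every integer prime to $N$ is $\equiv\pm1 \pmod N$.

Let $Y$ be the fine moduli scheme over $\Z[1/N]$ of elliptic curves $E$ with an isomorphism $G\simeq E[N]$ taking the standard pairing to the Weil pairing. Its geometric fibres are projective lines minus $2r+2$ cusps. Let $\sE\to Y$ be the universal curve and $E_y$ its fibre at $y$. Let $W=W_m$ be the $m$-th fibre power of $\sE$, and $\Wb=\Wb_m$ Deligne's compactification \cite{deligne}, \cite[\S\S2--4]{scholl}. It is smooth and projective over $\Z[1/N]$, of relative dimension $m+1$.

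The group $\Gamma=(G\rtimes\{\pm1\})^m\rtimes\mathfrak S_m$ acts on $W$ and $\Wb$ by translations, inversions and permutations. Let $\eps$ be the idempotent attached to the character which is $1$ on translations and $-1$ on each inversion of one coordinate and on each transposition. It is defined over $\Z[1/N]$ and equals its transpose. By definition $\sW=\sW_m(N)=(\Wb,\eps)$.

By \cite[\S1]{scholl}, the cohomology of $\sW$ lies in degree $m+1$. Over $\C$, its holomorphic $(m+1)$-forms are the $f(\tau)\,d\tau\,dz_1\cdots dz_m$ with $f\in S_{m+2}(\Gamma(N))$.

In this section the ground field is any field of characteristic prime to $N$. The first lemma is a form of \cite[Th.~3.1.0]{scholl}.

\begin{lemma}\label{boundary}
Let $D=\Wb-W$. Over the algebraic closure, $D$ has a finite stratification by tori, which are permuted by $\Gamma$. For every variety $S$, $\eps$ kills $CH(D\times S)$. Consequently restriction gives isomorphisms
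\[\eps\, CH(\Wb\times S)\simeq\eps\, CH(W\times S),\qquad \End(\sW)\simeq\eps\, CH^{m+1}(W\times W)\,\eps .\]
\end{lemma}

\begin{proof}
We may assume the field algebraically closed. Near a cusp, the fibre power of the Tate curve is the toroidal scheme given by the decomposition of $(\R/N\Z)^m$ into unit cubes. Deligne's resolution blows up in turn the loci where $m,m-1,\dots,2$ coordinates are nodes. This amounts to star subdivision at the centres of the cubes of dimension $m,m-1,\dots,2$. So $D$ is stratified by tori $O$ indexed by the resulting cells. By localization and homotopy invariance, $CH(D\times S)$ is spanned by the classes $[\overline O]\times z$.

The group $\Gamma$ acts on $(\R/N\Z)^m$ through $(\Z/N\rtimes\{\pm1\})^m\rtimes\mathfrak S_m$, and our character is the determinant of the linear part. It is therefore enough to see that each cell is stable under a reflection.

A cell is the convex hull of a face $c$ and the centres of a chain of cubes $Q_1\subset\dots\subset Q_s$ of dimension $\ge2$ containing $c$. Here $s\ge0$, and $c$ is empty, a vertex or an edge. If $c$ is an edge, reflect in its perpendicular bisector. If $c$ is a vertex and $s=0$, take a coordinate reflection fixing it. Otherwise, exchange two edges of $Q_1$ issuing from one vertex, taken to be $c$ if $c$ is not empty.
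\end{proof}

\begin{lemma}\label{det}
Let $B$ be a smooth variety over $Y$, and let $u=(u_1,\dots,u_m)$ be a $Y$-morphism $B\to W$, with graph $\Gamma_u$. The class $\eps\Gamma_u\in CH^m(B\times_YW)$ is an alternating multilinear function of $u_1,\dots,u_m\in\sE(B)$. In particular:

\textup{a)} $\eps\Gamma_{[n]}=n^m\eps$, where $[n]$ is multiplication by $n$ on $W$.

\textup{b)} In characteristic $0$, let $B_a\subset W$ be defined by $\sum a_iP_i=0$, where $a\in\Z^m-\{0\}$. For every variety $S$, $\eps$ kills the image of $CH(B_a\times S)$ in $CH(W\times S)$.
\end{lemma}

\begin{proof}
For $v\in\sE(B)$ put $\delta(v)=\frac12([v]-[-v])\in CH^1(B\times_Y\sE)$. By Abel's theorem, $\delta(v+w)-\delta(v)-\delta(w)$ is pulled back from $B$. It is odd under inversion, so it is zero. Thus $\delta$ is additive, and kills torsion sections. Since $\Gamma_u=\prod_i\mathrm{pr}_i^*[u_i]$, we get
\begin{equation}\label{eqdet}
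\eps\Gamma_u=\frac1{m!}\det\bigl(\mathrm{pr}_j^*\delta(u_i)\bigr)_{i,j}.
\end{equation}
This proves the first assertion and a). For b), note that $B_a$ is smooth and proper over $Y$, and that the components of its inclusion $u$ are linearly dependent. So the relative correspondence $\eps\Gamma_u$, which induces $\eps\circ u_*$, is zero.
\end{proof}

\section{Hecke correspondences}\label{s2}

In this section we work over $\C$.

\subsection{Correspondences supported on isogenies}
For $e\ge1$ prime to $N$, let $\xi_e$ be the automorphism $\mathrm{diag}(1,e)$ of $G$. Call an isogeny $\varphi:E_y\to E_{y'}$ \emph{admissible} if its degree $e$ is prime to $N$ and it induces $\xi_e$ on $G$. Composites of admissible isogenies are admissible. Every admissible isogeny is $n\varphi_0$, with $\varphi_0$ cyclic and admissible and $n\in 1+N\Z$. From now on, the indices $e,e'$ are prime to $N$.

Let $Z_e\subset Y\times Y$ be the locus of pairs joined by a cyclic admissible isogeny of degree $e$. It is the image of the modular curve of $\Gamma(N)\cap\Gamma_0(e)$. So it is an irreducible curve, finite over both factors. At a point of $Z_e$ without complex multiplication, the isogeny is unique and generates $\Hom(E_y,E_{y'})$. In particular the $Z_e$ are distinct. Put
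\[R=\varinjlim_Z\,CH_{m+1}\bigl((W\times W)|_Z\bigr),\qquad \sH=\eps R\eps,\]
where $Z$ runs through the finite unions of curves $Z_e$. The supports are proper over both factors, so composition by refined intersection products makes $R$ a ring.

Lemma~\ref{boundary} gives a map $\rho:\sH\to\End(\sW)$. It is a ring homomorphism, because the points added to $Z$ in compactifying are pairs of cusps.

The Hecke correspondence $T_e$ is the cycle of pairs $(P,\varphi P)$, with $P\in E_y^m$ and $\varphi$ running through the admissible isogenies of degree $e$. It is defined over $\Q$. We also write $T_e$ for $\eps T_e\eps\in\sH$.

Let $\Omega$ be an algebraic closure of $\C(Y)$. For $\gamma\in R$ and non-constant points $y,y'\in Y(\Omega)$, restriction to the generic points of $Z$ gives a morphism of Chow motives over $\Omega$
\[\gamma_{y,y'}:h(E_y^m)\to h(E_{y'}^m),\]
which we take to be zero if $(y,y')\notin Z$. The projections of $Z$ are generically \'etale, so
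\begin{equation}\label{matrix}
(\gamma'\gamma)_{y,y''}=\sum_{y'}\gamma'_{y',y''}\circ\gamma_{y,y'} .
\end{equation}
Hence the $\gamma\in\sH$ all of whose $\gamma_{y,y'}$ are homologically trivial form a two-sided ideal $I$.

For $\gamma\in\sH$, the cohomology classes of the fibres of $\gamma$ over a dense open subset of $Z_e$ form a flat family of morphisms of Hodge structures
\[\Sym^mH_1(E_y)\to\Sym^mH_1(E_{y'}).\]
These Hodge structures are absolutely irreducible at a point without complex multiplication. So the family is $c_e(\gamma)\Sym^m\varphi_*$ for a rational number $c_e(\gamma)$, and $I$ is the common kernel of the $c_e$. We have $c_e(T_e)=1$, and $c_{e'}(T_e)=0$ for $e'>e$. Therefore, if $\gamma$ is supported over $\bigcup_{e'\le e}Z_{e'}$, then
\begin{equation}\label{triangular}
\gamma\in c_e(\gamma)T_e+\sum_{e'<e}\Q\, T_{e'}+I .
\end{equation}

\begin{lemma}\label{nil}
The ideal $\rho(I)$ of $\rho(\sH)$ is nilpotent, and it acts as zero on the cohomology of $\sW$.
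\end{lemma}

\begin{proof}
Fix a non-constant $y\in Y(\Omega)$. The motive $h(E_y^m)$ is finite-dimensional. So its numerically trivial endomorphisms form a nilpotent ideal \cite[Prop.~9.1.14]{ak}, say with vanishing $\nu$-th power. The motives $h(E_{y'}^m)$ with $E_{y'}$ isogenous to $E_y$ are all isomorphic to $h(E_y^m)$. By \eqref{matrix}, a product of $\nu$ elements of $I$ therefore vanishes over the generic points of its support.

Such a product is represented by a cycle lying over finitely many closed points $(x,x')$ of $Y\times Y$. Its image under $\rho$ is a sum of correspondences $i_{x'*}\circ c\circ i_x^*$, where $i_x:E_x^m\to\Wb$ is the inclusion. Now $i_x^*\circ i_{x'*}=0$, since two fibres are either disjoint, or equal with trivial normal bundle. Hence $\rho(I)^{2\nu}=0$.

For the second assertion, let $\pi:(W\times W)|_Z\to Z$ be the projection. The summand of $R\pi_*\Q$ cut out by $\eps\times\eps$ is a local system $\mathbb V$ placed in degree $2m$. The Borel--Moore class of $\gamma\in\sH$ thus lies in $H_2^{BM}(Z,\mathbb V^\vee)$. This group injects into the corresponding group for any smooth dense open subset of $Z$, and the image there is the family of classes of the fibres of $\gamma$. It is zero if $\gamma\in I$.
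\end{proof}

\subsection{A rational equivalence}

\begin{prop}\label{relation}
If $e\ge rm$, then $\rho(T_e)\in\sum_{e'<e}\Q\,\rho(T_{e'})+\rho(I)$.
\end{prop}

\begin{proof}
By \eqref{triangular}, it suffices to find $\gamma\in R$, supported over $\bigcup_{e'\le e}Z_{e'}$, such that $\rho(\eps\gamma\eps)=0$ and $c_e(\eps\gamma\eps)\ne0$. We do so in five steps.

\smallskip
1) \emph{Two vector bundles.} Let $\sL=\sO(N\cdot 0)$ on $\sE$, and let $V$ be the dual of its direct image on $Y$. The inclusion $\sL^{-1}\subset V$ embeds $\sE$ in the bundle $\PP(V)$ of lines in $V$. Each fibre is a plane cubic if $N=3$, and an intersection of two quadrics if $N=4$. In both cases it is cut out by $r$ forms of degree $d$, where $rd=N$. These forms make up a bundle $J\subset\Sym^dV^\vee$ of rank $r$. Evaluation is a homogeneous map $V\to J^\vee$ of degree $d$, whose zero locus is the cone over $\sE$.

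Now work over $Y\times Y$. Write $E,\sL$ for the objects coming from the first factor, and $E',\sL',V',J'$ for those coming from the second. Let $g\in G$ act on $E$ by translation by $g$, and on $E'$ by translation by $\xi_e(g)$.

Using the theta groups of $\sL^e$ and $\sL'$, the action of $g$ lifts, up to a scalar, to the bundle $\sL^e\otimes V'$ on $E$. The commutator pairing of $\sL$ and of $\sL'$ is the Weil pairing $\langle\ ,\ \rangle$. So the commutator of lifts of $g$ and $h$ is
\[\langle g,h\rangle^{e}\,\langle\xi_eg,\xi_eh\rangle^{-1}=1 .\]
The resulting extension of $G$ by $\mathbf G_m$ is commutative. It therefore splits over a finite \'etale cover $S\to Y\times Y$, and we fix a splitting.

Over $S$, the bundles $\sL^e\otimes V'$ and $\sL^{de}\otimes J'^\vee$ descend to bundles $\sF$ and $\sG$ on $C=E/G$. The equations of $E'$ descend to a homogeneous map $f:\sF\to\sG$ of degree $d$. On each fibre of $C\to S$,
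\[\deg\sF=\frac{N\cdot Ne}{N^2}=e,\qquad \deg\sG=\frac{r\cdot Nde}{N^2}=e .\]
The cohomology of a bundle on $C$ is the $G$-invariant part of that of its pull-back to $E$. Hence $\sF$ and $\sG$ have no $H^1$ on the fibres, and their direct images $H^0(C,\sF)$ and $H^0(C,\sG)$ are vector bundles of rank $e$ on $S$.

\smallskip
2) \emph{The cycle.} Let $U\subset W$ be the open set where $N(P_i-P_j)\ne0$ for all $i\ne j$ and $N^2\sum_iP_i\ne0$. Put
\[\Sigma=\PP\bigl(H^0(C,\sF)\bigr)\times_{Y\times Y}(U\times W).\]
This variety is smooth of dimension $2m+1+e$, and proper over $U\times W$. We write its points as $(s,P,Q)$, with $P\in E^m$, $Q\in E'^m$, and $s$ a nonzero invariant section of $\sL^e\otimes V'$, taken up to a scalar.

The values $s(P_i)$ define a section of the bundle
\[\sN=\bigoplus_{i=1}^m\sO(1)\otimes\sL^e_{P_i}\otimes\bigl(V'/\sL'^{-1}_{Q_i}\bigr),\]
of rank $(N-1)m$. Let $\Sigma_1$ be its zero scheme. On $\Sigma_1$, the vector $s(P_i)$ lies on the line corresponding to $Q_i$.

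The images $\bar P_i$ of the $P_i$ in $C$ are distinct. On each fibre, the pull-back of $\sG(-\sum\bar P_i)$ to $E$ is a sum of $r$ copies of
\[\sL^{de}\Bigl(-\sum_{i}\sum_{g\in G}(P_i+g)\Bigr).\]
This line bundle has degree $Nd(e-rm)\ge0$. If the degree is zero, it is nontrivial because $N^2\sum P_i\ne0$. So its $H^1$ vanishes in all cases. It follows that
\[\sK=\sO(d)\otimes H^0\bigl(C,\sG(-\textstyle\sum\bar P_i)\bigr)\]
is a subbundle of rank $e-rm$ of $\sO(d)\otimes H^0(C,\sG)$ on $\Sigma$, namely the kernel of evaluation at the $\bar P_i$.

The map $f$ vanishes identically on the line corresponding to $Q_i$. So over $\Sigma_1$, $f(s)$ is a section of $\sK$. Let $\Sigma_2\subset\Sigma_1$ be its zero scheme. Applying to $[\Sigma]$ the localized top Chern classes of the two sections in turn \cite[\S14.1]{fulton}, we obtain a class $z$ on $\Sigma_2$, of dimension
\[(2m+1+e)-(N-1)m-(e-rm)=m+1 .\]
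Choose a cycle representing $z$, push it forward to $U\times W$, and let $\gamma$ be its closure in $W\times W$.

\smallskip
3) \emph{Vanishing.} The image of $z$ in $CH(\Sigma)$ is $c_{\mathrm{top}}(\sK)\,c_{\mathrm{top}}(\sN)$. The involution $Q_1\mapsto-Q_1$ of $\Sigma$ preserves $\sK$. It also preserves the class of $\sN$ in $K_0(\Sigma)$, because $\sL'$ is symmetric. So the class of $\gamma$ in $CH(U\times W)$ is invariant under this involution, and is killed by $\eps$ acting on the second factor.

Thus $\eps\gamma\in CH(W\times W)$ comes from $(W-U)\times W$. Since $W-U$ is a finite union of subvarieties $B_a$, Lemma~\ref{det}~b) gives $\eps\gamma\eps=0$ in $CH(W\times W)$.

\smallskip
4) \emph{Support.} Let $(s,P,Q)$ be a closed point of $\Sigma_2$. As $f(s)=0$, the section $s$ defines a $G$-equivariant morphism $\psi:E\to E'\subset\PP(V')$. We have $\psi^*\sL'\simeq\sL^e(-\Delta)$, where $\Delta$ is the divisor of zeros of $s$.

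Write $\psi=\varphi+c$, with $\varphi$ a homomorphism and $c\in E'$. Equivariance means that $\varphi$ induces $\xi_e$ on $G$. So $\varphi\ne0$, and $\deg\varphi\equiv e\pmod N$ by the Weil pairing. Hence $\varphi$ is admissible. Comparing degrees, we find $\deg\varphi\le e$, with equality if and only if $\Delta=0$.

So $\gamma$ is supported over $\bigcup_{e'\le e}Z_{e'}$. It defines an element of $R$, and $\rho(\eps\gamma\eps)=0$ by 3).

\smallskip
5) \emph{The leading coefficient.} Remove from $Y\times Y$ the curves $Z_{e'}$ with $e'<e$. Over a point of $S$ lying above what is left of $Z_e$, the isogeny $\varphi$ of 4) is cyclic of degree $e$, and $\Delta=0$. Then $\psi$ determines $s$, and $Q_i=\psi(P_i)$ for all $i$. There are finitely many possibilities for $\varphi$. There are also finitely many for $c$, because the map $c\mapsto(\varphi+c)^*\sL'$ from $E'$ to $\Pic(E)$ is not constant.

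For a given $\varphi$, at least one $c$ does occur. Indeed, the line subbundle
\[\sL^e\otimes(\varphi+c)^*\sL'^{-1}\subset\sL^e\otimes V'\]
is $G$-stable of degree $0$, so it descends to a line subbundle $M_c\subset\sF$ of degree $0$. The morphism $E'\to\Pic^0(C)$, $c\mapsto M_c$, is not constant, hence is onto. When $M_c$ is trivial, a generator of $M_c$ is a section $s$ as required.

Over our open set, $\Sigma_2$ therefore has the expected dimension $m+1$. So $z$ restricts there to the fundamental cycle of $\Sigma_2$. Over a very general point of $Z_e$, the fibre of $\gamma$ is then a nonzero effective combination of graphs of maps $P\mapsto(\varphi P_i+c)_i$. Each is homologous to the graph of $\varphi\times\dots\times\varphi$. Hence $c_e(\eps\gamma\eps)>0$.
\end{proof}

The bound $e\ge rm$ is exactly the one needed for the next result.

\begin{prop}\label{hecke}
An element of $\rho(\sH)$ which acts as zero on the cohomology of $\sW$ is nilpotent.
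\end{prop}

\begin{proof}
By \eqref{triangular}, Proposition~\ref{relation} and induction on $e$,
\[\rho(\sH)=\sum_{e<rm}\Q\,\rho(T_e)+\rho(I).\]
In view of Lemma~\ref{nil}, it suffices to show that the $T_e$ with $e<rm$ are linearly independent as operators on $S_{m+2}(\Gamma(N))$.

Write $E_\tau=\C/(\Z+\Z\tau)$, with level structure $(1/N,\tau/N)$, and expand a cusp form as $f=\sum_{n\ge1}a_n(f)x^n$, where $x=\exp(2\pi i\tau/N)$. The admissible isogenies of degree $e$ from $E_\tau$ are the maps $z\mapsto\pm az$ to $E_{(a\tau+b)/a'}$, where $aa'=e$, $a>0$, $b\in N\Z/Na'\Z$ and $\pm a\equiv1\pmod N$. In $T_e^*f$, the terms with $a=1$ contribute $\sum_n a_{en}(f)x^n$. Those with a given $a>1$ contribute a series in $x^a$. Hence
\[a_1(T_e^*f)=a_e(f).\]

The compactified curve is $\PP^1$. Its Hodge bundle $\omega$ has degree $r$, since $\omega^2\simeq\Omega^1(\mathrm{cusps})$. So
\[S_{m+2}(\Gamma(N))=H^0(\PP^1,\omega^m\otimes\Omega^1)\simeq H^0(\PP^1,\sO(rm-2)).\]
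This space contains forms of each order $1,\dots,rm-1$ in $x$. The functionals $a_1,\dots,a_{rm-1}$ are therefore independent.
\end{proof}

\section{Rational equivalence and numerical equivalence}\label{s3}

We return to the finite field $k$, and write $F_M$ for the Frobenius endomorphism of a motive $M$.

\begin{thm}\label{frob}
Suppose that $q\equiv1\pmod N$. Then $F_{\sW}$ is killed by a nonzero polynomial in $\Q[T]$ whose roots are all eigenvalues of $F_{\sW}$ on the cohomology of $\sW$.
\end{thm}

\begin{proof}
Let $\Phi\in\Q[T]$ be the characteristic polynomial of $T_p$ on the Betti cohomology of $\sW$. By Proposition~\ref{hecke}, $\Phi(T_p)^\nu=0$ in $\End(\sW_\C)$ for some $\nu$. Rational Chow groups inject under field extension, so this relation holds over $\Q$. Specialization respects composition of correspondences \cite[\S20.3]{fulton}. So the specialization $t\in\End(\sW_{\F_p})$ of $T_p$ satisfies $\Phi(t)^\nu=0$. Its characteristic polynomial on $l$-adic cohomology is $\Phi$.

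Let $F$ be the Frobenius of $\Wb$ over $\F_p$, and define $\chi=\pm1$ by $\chi\equiv p\pmod N$. We claim that
\begin{equation}\label{ES}
tF=F^2+c\quad\text{in }\End(\sW_{\F_p}),\qquad\text{where } c=\chi^mp^{m+1}.
\end{equation}
By Lemma~\ref{boundary}, this can be checked on $W\times W$.

Over $\Z_{(p)}$, the moduli curve of admissible isogenies of degree $p$ is finite and flat over $Y$. Its special fibre is the reduced union of two copies of $Y$ \cite[Ch.~V--VI]{dr}. These parametrize the isogenies $\mathrm{Fr}:E_y\to E_{F(y)}$ and $\chi\,\mathrm{Ver}:E_{F(y)}\to E_y$, both of which induce $\xi_p$ on $G$. Thus $t=\eps(\Gamma_F+\Theta)\eps$ on $W\times W$, where $\Theta$ is the variety of pairs $(P,\chi\,\mathrm{Ver}\,P)$.

The cycle $\Theta\circ\Gamma_F=(F\times1)^*\Theta$ is supported on $\Gamma_{[\chi p]}$. Its multiplicity is $p$, because $F\times1$ is finite flat of degree $p^{m+1}$ and maps $\Gamma_{[\chi p]}$ onto $\Theta$ with degree $p^m$. Since $F$ commutes with $\eps$, Lemma~\ref{det}~a) gives \eqref{ES}.

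Frobenius is central, so \eqref{ES} shows that $F$ is invertible and that $t=F+cF^{-1}$. Hence $F$ is killed by the polynomial $\bigl(T^{\deg\Phi}\Phi(T+c/T)\bigr)^\nu$. Each of its roots $\alpha$ satisfies $\alpha+c/\alpha=\beta+c/\beta$ for some eigenvalue $\beta$ of $F$ on cohomology. That is, $\alpha=\beta$ or $\alpha=c/\beta$.

Finally write $q=p^a$, so that $F_\sW=F^a$. The hypothesis gives $\chi^a=1$, so $\alpha^a$ is $\beta^a$ or $q^{m+1}/\beta^a$. Both are eigenvalues of $F_\sW$, by Poincar\'e duality.
\end{proof}

\begin{cor}\label{vanish}
A non-resonant modular motive $M$ satisfies $H^i(M,\Q(n))=0$ for all $i$ and $n$, over $k$ and over every algebraic extension of $k$. This applies to $\sW_m(N)$ for every even $m>0$.
\end{cor}

\begin{proof}
Non-resonance is stable under finite extension. Rational motivic cohomology injects under finite extensions and commutes with their limits. So it suffices to treat a finite field with $q\equiv1$ modulo each level occurring in $M$.

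The conclusion of Theorem~\ref{frob} holds for motives of abelian type, by \cite[Prop.~9.1.14]{ak}. It passes to tensor products, because $F_{M'\otimes M''}=F_{M'}\otimes F_{M''}$. Hence $F_M$ is killed by a polynomial $\Psi$ with $\Psi(q^n)\ne0$ for all $n$. On the other hand, $F_M$ acts on $H^i(M,\Q(n))$ as multiplication by $q^n$ \cite{soule,geisser}. This vector space is therefore zero.
\end{proof}

\begin{thm}\label{main}
Every $X\in B^+(k)$ satisfies \textup{(T)}, \textup{(B)} and \textup{(P)}.
\end{thm}

\begin{proof}
The three statements make sense for Chow motives. They are stable under Tate twists, direct sums and direct summands. They also descend from a finite extension of $k$, by taking Galois invariants. We may thus assume that $h(X)$ is a summand of $A\oplus M$, where $A$ is a sum of twists of motives of abelian varieties and $M$ is a sum of non-resonant modular motives.

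For $M$, the motivic cohomology vanishes by Corollary~\ref{vanish}, and there are no Tate classes, by non-resonance. For $A$, statement (T) is \cite[Th.~3.1]{milne2}, and (B) and (P) follow by \cite[Th.~1 and Cor.~2.2]{kahn}.
\end{proof}

\begin{rem}
By \cite[Th.~2.9]{tate}, it follows that for a variety $X\in B^+(k)$ the order of the pole of $\zeta(X,s)$ at $s=n$ is $\dim_\Q CH^n(X)$. Statement (P) means that $K_i(X)$ is torsion for $i>0$.
\end{rem}

\section{Applications}\label{s4}

To verify the examples, we use a variant of the Chow--K\"unneth generation property of \cite{cl}. We work over $\bar k$.

Let $\sS$ be a set of motives of the form $(T,\pi)$, containing $\un$. Let $X$ be a variety or a Deligne--Mumford quotient stack. We say that $X$ is \emph{$\sS$-generated} if, for every smooth projective $S$, the group $CH(X\times S)$ is spanned by the classes
\[(\mathrm{pr}_{X\times S})_*(z\cdot\gamma),\qquad (T,\pi)\in\sS,\quad z\in\pi\, CH(T\times S),\quad\gamma\in CH(T\times X).\]
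The product is taken on $T\times X\times S$. It makes sense because $T\times S$ is smooth.

A point is $\sS$-generated. The property passes to open subsets, to products with affine spaces, to projective bundles and to images under finite surjective morphisms. It holds for $X$ if it holds for a closed subset and for its complement: extend each $\gamma$ by closure and use the localization sequence.

\begin{lemma}\label{summand}
If $X$ is an $\sS$-generated smooth projective variety, or smooth proper stack, then $h(X)$ is a summand of a finite sum of Tate twists of members of $\sS$.
\end{lemma}

\begin{proof}
Choose a generically finite surjection $g:S\to X$ with $S$ smooth and projective, by de Jong's theorem. Then $g_*:h(S)\to h(X)$ is split by a multiple of $g^*$. (For a stack, this realizes $h(X)$ as an ordinary Chow motive; cf.\ \cite{toen}.) The hypothesis, applied to the graph of $g$, says that $g_*$ factors through a sum as in the statement.
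\end{proof}

We shall use the decomposition of $W_n$ as a relative Chow motive over $Y$. One has $h(\sE/Y)=\un\oplus h_1\oplus L$, with $\Sym^2h_1\simeq L$ and $\Sym^3h_1=0$ \cite{kunnemann}. By the Clebsch--Gordan rule, $h_1^{\otimes b}$ is then a sum of motives $\Lambda^mh_1\otimes L^{(b-m)/2}$; see \cite{ancona}. Moreover $\Lambda^mh_1=(W_m/Y,\eps)$, by \eqref{eqdet} applied to the identity. So for every smooth $S$, relative correspondences induce an isomorphism
\begin{equation}\label{CG}
CH(W_n\times S)\simeq\bigoplus_{m=0}^n\bigl(\eps\, CH(W_m\times S)\bigr)^{\oplus\mu_{n,m}}
\end{equation}
for certain multiplicities $\mu_{n,m}$. The involution $-1$ acts on the $m$-th term by $(-1)^m$. For $m=0$ we put $W_0=Y$ and $\eps=1$.

\begin{prop}\label{examples}
The motives of $\Mb_{1,n}$ and of $K_n$ are, over a finite extension of $k$, summands of finite sums of twists of $\un$ and of motives $\sW_m(N)$ with $m>0$ even and $N\in\{3,4\}$. The same holds for $\Wb_n(N)$ if all $m$ with $1\le m\le n$ are allowed. Hence Examples \textup{a)} to \textup{d)} belong to $B^+(k)$.
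\end{prop}

\begin{proof}
Choose $N\in\{3,4\}$ prime to $p$, with $N=4$ in the case of $K_n$. Let $\sS$ consist of $\un$ and the $\sW_m$ with $1\le m\le n$. Let $\sS^+$ consist of $\un$ and those with $m$ even.

For $m>0$, the map $\eps\,CH(\Wb_m\times S)\to\eps\,CH(W_m\times S)$ is onto, and $W_m\times_YW_n$ is closed in $\Wb_m\times W_n$. For $m=0$, the map $CH(S)\to CH(Y\times S)$ is onto, since $Y$ is open in the affine line. So \eqref{CG} shows that $W_n$ is $\sS$-generated. By Lemma~\ref{boundary}, so is $\Wb_n$.

Now let $j\le n$, let $W'\subset W_j$ be an open subset stable under $-1$, and let $W'\to X$ be finite, surjective and invariant under $-1$. Push-forward to $X$ kills the terms of \eqref{CG} with $m$ odd. So $X$ is $\sS^+$-generated.

This applies to $X=\sM_{1,j+1}$, with $W'$ the locus where $0,P_1,\dots,P_j$ are distinct. Each stratum of $\Mb_{1,n}$ is a finite image of a product of spaces $\sM_{0,i}$ and at most one $\sM_{1,j+1}$. The $\sM_{0,i}$ are open in affine spaces. So $\Mb_{1,n}$ is $\sS^+$-generated.

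It also applies to the open subset of $K_n$ which is the quotient of the locus in $W_n$ where $-1$ acts freely. The fixed locus in $W_n$ is a union of copies of $Y$, because the $2$-torsion of $\sE$ is constant. The fixed locus in a boundary torus is empty or a coset of a subgroup, so it is a finite union of tori. The rest of $K_n$ is therefore a finite image of a variety stratified by open subsets of tori and by projective bundles over tori and over $Y$. So $K_n$ is $\sS^+$-generated.

Lemma~\ref{summand} now gives the assertions over $\bar k$, hence over a finite extension of $k$. In Examples a), b) and c), the modular motives which occur have odd weights. In d), they are non-resonant by their weights or by hypothesis.
\end{proof}

\begin{cor}\label{m1n}
Over every finite field, $\Mb_{1,n}$ satisfies \textup{(T)}, \textup{(B)} and \textup{(P)}. The cycle map from $CH^*(\Mb_{1,n})\otimes\Q_l$ to the even cohomology is bijective, and $CH^*(\Mb_{1,n})$ is spanned by the closures of the strata.
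\end{cor}

\begin{proof}
The first assertion follows from Theorem~\ref{main} and Proposition~\ref{examples}. By (B), the intersection pairing on the Chow ring is nondegenerate. So the cycle map is injective, also after tensoring with $\Q_l$.

Petersen \cite{petersen} proved that the closures of the strata span the even rational cohomology of $\Mb_{1,n}$ over $\C$. As $\Mb_{1,n}$ is smooth and proper over $\Z$, the same is true of the $l$-adic cohomology in characteristic $p$. The remaining assertions follow.
\end{proof}

\begin{cor}\label{generic}
Let $E$ be the generic Weierstrass curve over the field $k(a_1,a_2,a_3,a_4,a_6)$. Every numerically trivial class in $CH^*(E^n)$ is zero.
\end{cor}

\begin{proof}
We may replace $k$ by $\bar k$. Let $\mathfrak E^n$ be the $n$-th fibre power of the universal curve over $\sM_{1,1}$. The space of nonsingular Weierstrass equations is a torsor over $\sM_{1,1}$ under a connected split solvable group. So the restriction $CH(\mathfrak E^n)\to CH(E^n)$ is onto.

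Pull-back along the finite \'etale cover $W_n\to\mathfrak E^n$ embeds $CH(\mathfrak E^n)$ in the part of $CH(W_n)$ fixed by $-1$. By Lemma~\ref{boundary} and Corollary~\ref{vanish}, this part reduces to the term $m=0$ of \eqref{CG}. That term is a sum of copies of $CH(Y)=\Q$, one for each summand $L^i$ of $h(W_n/Y)$.

The coordinates of a class in this sum are computed by relative correspondences to the $L^i$. They are thus intersection numbers on the geometric generic fibre, and they vanish if the class is numerically trivial there.
\end{proof}

\section{Outlook}\label{s5}

The statement one would like is (B) for all smooth projective varieties over $k$, and Theorem~\ref{T1} falls well short of it. If (T) and (B) hold in general, then every such variety is of abelian type \cite[\S6]{kahn}. The interest of $B^+(k)$ is that membership can be checked in cases where no correspondence with an abelian variety is known.

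The method has two limits. The first is the level. Proposition~\ref{relation} uses that an elliptic normal curve of degree $N$ is a complete intersection, and Proposition~\ref{hecke} uses that the modular curve has genus $0$. We prove nothing for higher levels, nor for fibre powers of an arbitrary elliptic surface.

The second is resonance. Theorem~\ref{frob} splits off, from any modular motive, the summand on which the eigenvalues of Frobenius have the form $\zeta q^n$, and shows that the complement has no motivic cohomology. It does not identify that summand. For this reason products such as $\Mb_{1,11}\times\Mb_{1,11}$ are not covered. If the motives $\sW_m(N)$ were finite-dimensional, Kahn's argument would give the implication (T) $\Rightarrow$ (B) for all modular motives. We have not proved that they are.

\end{document}
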